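\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\def\R{\mathbb{R}}
\def\HP{\mathbb{H}P}
\def\SO{\mathbf{SO}}
\def\Sp{\mathbf{Sp}}
\def\GL{\mathbf{GL}}
\def\spn{\mathfrak{sp}(n)}
\def\M{{\widehat M}}
\def\eps{\varepsilon}
\def\s{\sigma}
\def\om{\omega}
\def\la{\langle}
\def\ra{\rangle}
\def\Ric{\mathrm{Ric}}
\def\Div{\mathop{\mathrm{div}}\nolimits}
\def\sym{\mathop{\mathrm{sym}}\nolimits}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cW{\mathcal{W}}
\def\proof{\noindent{\bf Proof.}\hskip2mm}
\def\qed{\quad$\Box$\par\medskip}
\def\step#1{\par\medskip\noindent{\it #1}\hskip2mm}

\title{Pinched $\SO(3)$--Connections and\\ Positive Quaternionic K\"ahler Manifolds}
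\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a differentiable sphere theorem for quaternionic K\"ahler geometry. If the curvature of an $\SO(3)$--connection over a closed $4n$--manifold is at every point sufficiently close to a quaternionic triple of 2--forms, then the connection can be deformed into the canonical connection of a quaternionic K\"ahler metric of positive scalar curvature. The pinching constant depends only on $n$. No bound on derivatives, Riemannian curvature, volume or diameter is assumed. Together with the recent solution of the LeBrun--Salamon conjecture, this characterizes the Wolf spaces by an open pointwise condition.
\end{abstract}

\tableofcontents

\section{Introduction}

The curvature of the Hopf bundle $S^{4n+3}\to\HP^n$ is the triple of local K\"ahler forms of its base. More generally, let $M^{4n}$, $n\ge2$, be a compact Riemannian manifold of positive scalar curvature with holonomy in $\Sp(1)\cdot\Sp(n)$, that is, a positive quaternionic K\"ahler manifold. Its local quaternionic bases form a principal $\SO(3)$--bundle with a canonical connection. If the metric is scaled to $\Ric=(n+2)g$, the curvature of this connection is again the triple of K\"ahler forms.

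These manifolds are very rigid. S.~Salamon \cite{sal} showed that the canonical bundle lifts to an $\Sp(1)$--bundle only for $\HP^n$. W.~Kramer, U.~Semmelmann and G.~Weingart \cite{ksw} showed, by passing to the hyperk\"ahler cone over this bundle, that only $\HP^n$ attains their lower bound for the Dirac spectrum. The conjecture of C.~LeBrun and S.~Salamon \cite{ls}, that every positive quaternionic K\"ahler manifold is symmetric, i.~e.~a Wolf space, has recently been proved in the preprints \cite{oai1} and \cite{hlw}.

All these results assume that the holonomy is reduced exactly, which is an overdetermined differential equation. The sphere theorems of Riemannian geometry, in contrast, recognize a model space from a pointwise inequality. The aim of this article is to prove a theorem of the second kind for quaternionic K\"ahler manifolds.

Let $S\to M$ be a principal $\SO(3)$--bundle. We identify $\mathfrak{so}(3)$ with $\R^3$ in such a way that a connection form $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ has curvature
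$$
 \om_i=d\alpha_i-\alpha_j\wedge\alpha_k,\qquad (i,j,k)\ \mbox{cyclic}.
$$
Following A.~Weinstein \cite{wei}, $\alpha$ is called {\it fat} if every nontrivial linear combination of the $\om_i$ is nondegenerate on the horizontal spaces.

\medskip\noindent{\bf Definition.}\hskip2mm
The connection $\alpha$ is {\it $\eps$--pinched} if every horizontal space carries a scalar product and orthogonal complex structures $J_1$, $J_2$, $J_3=J_1J_2$ such that
$$
 \sum_i\big|\om_i-\la J_i\,\cdot\,,\cdot\,\ra\big|^2\le\eps^2 .
$$

\begin{Theorem}\label{main}
For every $n\ge2$ there is $\eps(n)>0$ with the following property. Let $S\to M$ be a principal $\SO(3)$--bundle over a closed connected $4n$--manifold, and let $\alpha$ be an $\eps(n)$--pinched connection on $S$. Then $S$ is the canonical bundle of a positive quaternionic K\"ahler metric on $M$, and $\alpha$ is joined to the canonical connection by a path of fat connections.
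\end{Theorem}

\begin{Corollary}\label{cor}
Under the hypotheses of the theorem the following holds.
\begin{enumerate}
\item[(i)] $M$ is diffeomorphic to a Wolf space, and $(S/\SO(2),d\alpha_1)$ is symplectomorphic to its twistor space.
\item[(ii)] If $S$ lifts to an $\Sp(1)$--bundle, the lift is isomorphic to the Hopf bundle $S^{4n+3}\to\HP^n$.
\end{enumerate}
\end{Corollary}

Part (i) uses \cite{oai1} or \cite{hlw}. The theorem and part (ii) are independent of these preprints. The hypothesis is purely algebraic: it gives no control of the derivatives of $\om$ or of the curvature of any metric, and it does not visibly exclude collapse. The corresponding statement for circle bundles is false, since every symplectic form is pointwise a K\"ahler form. Our constant $\eps(n)$ is not explicit, and we do not treat negative scalar curvature.

The closest earlier work is in dimension four, where fat connections are the definite connections of J.~Fine and D.~Panov \cite{fp}. Fine \cite{fine} conjectured a gauge theoretic sphere theorem for them, without pinching. He also introduced a flow of connections and proved that it is stable near a given anti--self--dual Einstein metric. For triples of closed forms in dimension four the analogous question is due to S.~Donaldson \cite{don} and is answered in the preprint \cite{oai2}. Fine and C.~Yao \cite{fy} studied a flow of such triples and used the maximum principle to control it for pinched data.

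Our proof also uses a flow of connections. It is chosen so that the pinching obeys a maximum principle and a suitable metric on $S$ is a super Ricci flow. To highest order the curvature evolves by the Ricci--harmonic flow of \cite{dwi} and \cite{fflms}. The choice of metric resembles the conformal time change of \cite{cmt}. The main difficulty is to exclude singularities. For this we work, as in \cite{ksw}, on a version of Swann's cone \cite{swann} over $S$, where the three forms become exact. An entropy of Perelman's type \cite{per} shows that a region of high curvature would lie inside a long, almost conical range of scales. Over such a range the primitives of the three forms converge to the contractions of the forms with a single vector field. This vector field is almost a homothety, and its existence contradicts the choice of the scale.

\section{Quaternionic Triples and Their Normal Form}

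Let $V$ be a real vector space of dimension $4n$. A {\it triple} is an element of $\Lambda^2V^*\otimes\R^3$. It is {\it quaternionic} if $\om_i=g_0(J_i\,\cdot\,,\cdot\,)$ for a scalar product $g_0$ and orthogonal complex structures $J_1$, $J_2$, $J_3=J_1J_2$. In that case $g_0=\om_1\om_2^{-1}\om_3$ as a map $V\to V^*$. Hence the quaternionic triples form one $\GL(V)$--orbit with stabilizer $\Sp(n)$. This orbit is invariant under $\SO(3)$.

We identify 2--forms with skew endomorphisms and use the scalar product $\la\Xi,\Xi'\ra=\mathrm{tr}\,\Xi^t\Xi'$. An endomorphism $\Xi$ acts on 2--forms by $\Xi\cdot\om=\om(\Xi\,\cdot\,,\cdot\,)+\om(\,\cdot\,,\Xi\,\cdot\,)$, and correspondingly on other tensors. The tangent space of the orbit is the image of the map
\begin{equation}\label{rho}
 \rho(\Xi)_i=J_i\Xi+\Xi^tJ_i,\qquad \ker\rho=\spn .
\end{equation}

\begin{Lemma}\label{normal}
Every triple in a $\GL(V)\times\SO(3)$--invariant neighbourhood of the quaternionic triples can be written uniquely as $\om_i=g_0(J_i\,\cdot\,,\cdot\,)+q_i$ with $q$ small and orthogonal to the image of $\rho$. The tensors $g_0$, $J$ and $q$ depend smoothly and equivariantly on $\om$, and every $\om_i$ is orthogonal to $\spn$.
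\end{Lemma}
\proof
Fix a quaternionic triple $\om^0$ and let $\mathcal N$ be the orthogonal complement of the image of $\rho$. The map $[\gamma,q]\mapsto\gamma(\om^0+q)$ on $\GL(V)\times_{\Sp(n)}\mathcal N$ is a local diffeomorphism along $q=0$. Suppose that $\gamma_l(\om^0+q_l)=\om^0+q_l'$ with $q_l,q_l'\to0$. The symmetric part of $\om_1\om_2^{-1}\om_3$ is an equivariant scalar product near $\om^0$, so a subsequence of $\gamma_l$ converges in $\GL(V)$. The limit lies in $\Sp(n)$, and local injectivity gives $\gamma_l\in\Sp(n)$ for large $l$ in this subsequence. Thus the map is injective for small $q$. Finally, $\rho(J_jk)_i=-2\delta_{ij}k$ for $k\in\spn$, so every $q_i$ is orthogonal to $\spn$. The same is true of $J_i$.
\qed

For small $\eps$ an $\eps$--pinched triple has $|q|\le C\eps$. We put
$$
 \psi(\om)=|q|^2_{g_0},\qquad G(\om)=e^{-A\psi}g_0 ,
$$
with a constant $A=A(n)$ to be fixed in Lemma \ref{super}. Until then $|q|$ is assumed small in terms of $A$, and the positive constants $c$, $C$ depend only on $n$ and not on $A$. Primes denote derivatives with respect to $\om$. For $T\in V^*\otimes\Lambda^2V^*\otimes\R^3$ we write $\psi''(T,T)=\sum_a\psi''(T_{e_a},T_{e_a})$ with an orthonormal basis $e_a$.

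\begin{Lemma}\label{convex}
If $G'(T)=0$ and the alternation of $T$ in $\Lambda^3V^*\otimes\R^3$ vanishes, then $\psi''(T,T)\ge c|T|^2$.
\end{Lemma}
\proof
By continuity it suffices to show that the quadratic form $\psi''(T,T)+|G'(T)|^2+|\mathrm{Alt}\,T|^2$ is positive definite where $q=0$. There it is nonnegative, and if it vanishes then $T_X=\rho(\xi_X)$ with skew endomorphisms $\xi_X$. The rest is the pointwise form of a lemma of Hitchin \cite{hit}.

Let $\bar X,\bar Y,\bar Z$ be of type $(0,1)$ and $X$ of type $(1,0)$ for $J_1$. The form $\om_2+i\om_3$ is a nondegenerate $(2,0)$--form. Evaluating the corresponding component of $\mathrm{Alt}\,T$ on $(X,\bar Y,\bar Z)$ shows that $\xi_{\bar Y}\bar Z-\xi_{\bar Z}\bar Y$ has type $(0,1)$. So $\la\xi_{\bar Y}\bar Z,\bar X\ra$ is symmetric in its first two arguments and skew in its last two, and therefore vanishes. The forms $\xi\cdot\om_1$ have no $(1,1)$--part, so the first component of $\mathrm{Alt}\,T$ on $(X,\bar Y,\bar Z)$ gives $\la\xi_X\bar Y,\bar Z\ra=0$. Hence $\xi$ commutes with $J_1$. In the same way it commutes with $J_2$, and $T=0$.
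\qed

\section{A Flow of Connections}

Let $\alpha$ be a connection with $|q|$ small. We regard $\om$ as a 2--form on $M$ with values in the adjoint bundle and give $M$ the metric $g=G(\om)$. Let $\nabla$ be the Levi--Civita connection coupled to $\alpha$, let $\Delta=-\nabla^*\nabla$, and put
$$
 T=\nabla\om,\qquad T_+=1+|T| .
$$
Every smooth equivariant tensor valued function $F$ of $\om$ satisfies
\begin{equation}\label{chain}
 \nabla F=F'(T),\qquad \Delta F=F'(\Delta\om)+F''(T,T),\qquad F'(\Xi\cdot\om)=\Xi\cdot F .
\end{equation}
Since $\nabla g=0$ and $d_\alpha\om=0$, Lemma \ref{convex} applies to $T$.

There is a unique 1--form $\xi$ with values in the complement of $\spn$ in $\mathfrak{so}(TM)$ such that $\nabla J_i=[\xi,J_i]$. It is linear in $T$. We consider the flow
\begin{equation}\label{flow}
 \partial_t\alpha=\tau:=-d_\alpha^*\om+\la\om,\xi\ra ,
\end{equation}
where $\la\om,\xi\ra_i(X)=\sum_a\om_i(e_a,\xi_Xe_a)$. Note that $|\tau|\le C|T|$ and $\partial_t\om=d_\alpha\tau$. Short time existence is proved in Appendix \ref{appA}.

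\begin{Lemma}\label{evol}
There are a quadratic map $Q$ and a triple $Z$, both smooth equivariant functions of $\om$, such that
\begin{equation}\label{dtau}
 d_\alpha\tau=\Delta\om-\Ric\cdot\om+Q(T,T)+Z .
\end{equation}
Where $q=0$, the map $Q$ does not depend on $A$, and $Z=2(n+2)\om$.
\end{Lemma}
\proof
As $d_\alpha\om=0$, the Weitzenb\"ock formula reads
$$
 d_\alpha d_\alpha^*\om=-\Delta\om+\Ric\cdot\om+\la\om,R\ra+\om*\om .
$$
Here $\la\om,R\ra_i(X,Y)=\sum_a\om_i(e_a,R_{X,Y}e_a)$, and $*$ denotes a universal contraction. The connection $\nabla-\xi$ on $TM$, coupled to $\alpha$, makes $J$ parallel. Its curvature is therefore $-\frac12\sum_k\om_k\otimes J_k$ modulo $\spn$, and
$$
 R\equiv d^\nabla\xi+\xi*\xi-\tfrac12\sum_k\om_k\otimes J_k\quad\mbox{mod }\spn .
$$
By Lemma \ref{normal} the $\spn$--part does not contribute to $\la\om,R\ra$. Since $d_\alpha\la\om,\xi\ra=\la\om,d^\nabla\xi\ra+T*\xi$, the terms with $d^\nabla\xi$ cancel in $d_\alpha\tau$. This gives (\ref{dtau}). The map $Q$ involves no second derivative of $G$, so it is independent of $A$ where $q=0$. The value of $Z$ is read off from $\HP^n$, where $T=0$ and $\Ric=(n+2)g$.
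\qed

We apply (\ref{chain}) and (\ref{dtau}) to $\psi$ and to $G$. The function $\psi$ is $\GL(V)$--invariant, $|\psi'|\le C|q|$, and $Z=2(n+2)\om+O(|q|)$. So Lemma \ref{convex} gives
\begin{equation}\label{maxpr}
 (\partial_t-\Delta)\psi\le-c|T|^2+C\psi .
\end{equation}
For the metric we obtain
\begin{equation}\label{gdot}
 \partial_tg+2\Ric=2(n+2)g+E+O(|q|),\qquad E=G'(Q(T,T))-G''(T,T) .
\end{equation}
Where $q=0$ we have $G'=g_0'$ and $G''=g_0''-A\psi''g_0$. By Lemma \ref{convex} and continuity,
\begin{equation}\label{Epos}
 E\ge(cA-C)|T|^2g .
\end{equation}

\section{The Geometry of $S$ and $\M$}

From now on $\alpha(t)$ is a solution of (\ref{flow}) with $|q|\le\eps$, and $\eps$ is small. We give $S$ the metric $g+\sum\alpha_i^2$. Let $\vartheta$ be the angular form of $S^1$, and let
$$
 \M=S\times S^1,\qquad N=\dim\M=4n+4,
$$
carry the product metric. All three metrics are denoted by $g$. The symbol $T$ always refers to the tensor on $M$.

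\begin{Lemma}\label{super}
The constant $A=A(n)$ can be chosen so that $\partial_tg+2\Ric\ge g$ on $S$.
\end{Lemma}
\proof
By O'Neill's formulas \cite[Ch.~9]{besse} the Ricci tensor of $S$ has horizontal part $\Ric_M-\frac12\sum\om_i^t\om_i$, vertical part $\frac12\delta_{ij}+\frac14\la\om_i,\om_j\ra$, and a mixed part proportional to $d_\alpha^*\om$. The time derivative of $\sum\alpha_i^2$ is mixed and linear in $\tau$. By (\ref{gdot}) the tensor in question is therefore $(2n+1)g+E+O(\eps)$ plus a mixed tensor of norm at most $C|T|$. For large $A$ the mixed tensor is absorbed by (\ref{Epos}) and the vertical part.
\qed

We fix this $A$. On $\M$ we then have
\begin{equation}\label{superM}
 0\le\partial_tg+2\Ric\le CT_+^2\,g .
\end{equation}
Put $d_\vartheta=d+\vartheta\wedge{}$. The K\"ahler forms of the cone over $S$ correspond on $\M$ to the triple
$$
 \hat\om_i=d_\vartheta\alpha_i=\om_i+\beta_i,\qquad \beta_i=\vartheta\wedge\alpha_i+\alpha_j\wedge\alpha_k .
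$$
The $\beta_i$ form a quaternionic triple on the four--dimensional vertical spaces of $\M\to M$. We use it to extend the $J_i$ to $T\M$. Let $D_t$ be the metric time derivative, given on vectors by $\partial_t+\frac12\partial_tg$. Then
\begin{equation}\label{Jest}
 |\hat\om_i-J_i|\le C\eps,\qquad |\nabla\hat\om_i|+|\nabla J_i|\le CT_+,\qquad |(D_t-\Delta)J_i|\le CT_+^2 .
\end{equation}
On $M$ these estimates follow from (\ref{chain}), (\ref{dtau}) and (\ref{gdot}). To pass to $\M$, write $T\M$ as the sum of the pull--back of $TM$ and a trivial bundle. The Levi--Civita connection differs from the direct sum connection by a tensor which is affine linear in $\om$. The operator $D_t$ differs from the direct sum operator by $O(|\tau|)$. Vertical derivatives of $\om$ and $J$ are algebraic by equivariance. So the additional terms are $O(1)$ in the second estimate and $O(T_+)$ in the third.

The form $\Omega=\sum\om_i^2$ descends to $M$ and represents a fixed multiple of $p_1(S)$. Let $\mu$ be the measure given by $\Omega^n\wedge\alpha_1\wedge\alpha_2\wedge\alpha_3$ on $S$, and by its product with $\vartheta$ on $\M$. We normalize it by a constant so that it is the Riemannian measure where $q=0$. Then
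$$
 \mu=e^{-\varphi}\,\mathrm{vol},\qquad |\varphi|\le C\eps,\qquad |\nabla\varphi|\le C|T| .
$$
Since $p_1(S)^n[M]$ is a nonzero integer,
\begin{equation}\label{mass}
 \mu(S)\ge c .
\end{equation}
From $\partial_t\Omega=2\,d\sum\tau_i\wedge\om_i$ we get $\partial_t\mu=\mathcal L_Y\mu$ for a horizontal vector field $Y$ with $|Y|\le C|T|$.

We say that a symmetric 2--tensor is of {\it divergence type} if it equals $\Div\Theta+\Theta'$, where $\Theta$ is a 3--tensor with $|\Theta|\le C|T|$ and $|\Theta'|\le C|T|\,T_+$. The tensors $\mathcal L_Yg$ and $\nabla^2\varphi$ are of this type. So is $\partial_tg=G'(d_\alpha\tau)+2\sum\alpha_i\tau_i$.

\section{Entropy and Noncollapsing}

In this section and the next all times lie in $[0,\bar t+1]$. The number $\bar t=\bar t(n)\ge1$ will be chosen in Proposition \ref{noncoll}. Until then it affects only how small $\eps$ has to be, and not the constants $c$ and $C$.

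For a smooth measure $\nu$ let $\Div_\nu$ be the associated divergence. On $S$ and on $\M$ we use two heat operators,
$$
 \Box=\partial_t-\Delta,\qquad \Box_\mu=\partial_t-Y-\Div_\mu\nabla=\Box-B,\qquad |B|\le C|T| .
$$
A probability measure $\nu^*$ at time $t^*$ has two {\it backward flows} $\bar\nu=e^{-\bar h}\mu$ and $\nu=e^{-h}\mu$, defined for $t\le t^*$ by
$$
 \frac d{dt}\int f\,d\bar\nu=\int\Box f\,d\bar\nu,\qquad \frac d{dt}\int f\,d\nu=\int\Box_\mu f\,d\nu .
$$
The first is adapted to Lemma \ref{super}. The second is adapted to entropy, because $\mu$ itself satisfies the second equation. We also use the weights $w=1+\psi/\eps$ and $v=1-\psi/\eps$. Both differ from $1$ by at most $\eps$, and (\ref{maxpr}) gives
\begin{equation}\label{weight}
 |\nabla w|\le C|T|,\qquad \Box w,\ \Box_\mu w\ \le\ -\frac c\eps|T|^2+C\eps .
\end{equation}

\begin{Lemma}\label{compare}
At each time $\|f\|_{L^1(\bar\nu)}\le2\|f\|_{L^{4/3}(\nu)}$ for all $f$, and the same holds with $\nu$ and $\bar\nu$ interchanged. If $\nu^*$ is smooth and positive, then
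$$
 \int\!\!\int\big(|T|^2+|\nabla(h-\bar h)|^2\big)\,d\bar\nu\,dt\le\eps .
$$
\end{Lemma}
\proof
Extend $f>0$ forward by $\Box f=0$ and put $p=4/3$. Then $\Box_\mu f^p\le-cf^{p-2}|\nabla f|^2+C|T|^2f^p$, so $\Box_\mu(wf^p)\le C\eps\,wf^p$ by (\ref{weight}). Hence $\int f\,d\bar\nu=\int f\,d\nu^*\le\|f\|_{L^p(\nu^*)}\le2\|f\|_{L^p(\nu)}$. The argument is symmetric in the two operators.

Integrating (\ref{weight}) gives $\int\!\int|T|^2d\bar\nu\,dt\le C\bar t\eps^2$. The relative entropy $\int(h-\bar h)\,d\bar\nu$ is nonnegative and vanishes at $t^*$. Its time derivative is $\int(|\nabla(h-\bar h)|^2+B(h-\bar h))\,d\bar\nu$. By Cauchy--Schwarz, $\int\!\int|\nabla(h-\bar h)|^2d\bar\nu\,dt\le\int\!\int|B|^2d\bar\nu\,dt$.
\qed

For a probability measure $\nu=e^{-h}\mu$ put
$$
 H=\int h\,d\nu,\qquad I=\int|\nabla h|^2d\nu,\qquad I_v=\int v|\nabla h|^2d\nu,
$$
$$
 \cA=\int|\nabla^2h|^2d\nu,\qquad \cB=\int|T|^2|\nabla h|^2d\nu .
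$$
The identity $\int|\nabla h|^4d\nu=\int\Div_\mu(|\nabla h|^2\nabla h)\,d\nu$ and Cauchy--Schwarz give
\begin{equation}\label{L4}
 I^2\le\int|\nabla h|^4d\nu\le C(\cA+\cB) .
\end{equation}

\begin{Lemma}\label{fisher}
Let $k=1$ on $S$ and $k=0$ on $\M$. Along the backward flow $\nu$ we have $\frac d{dt}H=-I$ and
$$
 \frac d{dt}I_v\ge(2-C\eps)\cA+\frac c\eps\cB+(k-C\eps)I .
$$
\end{Lemma}
\proof
After pulling back by the flow of $-Y$, the measure $\mu$ is constant in time and $e^{-h}$ solves the backward heat equation of $\Div_\mu\nabla$. This gives the first formula. Bochner's formula gives
$$
 \frac d{dt}I_v=\int\Big((\Box_\mu v)|\nabla h|^2+2v|\nabla^2h|^2+v\,P(\nabla h,\nabla h)\Big)d\nu,
$$
where
$$
 P=(2\Ric+\partial_tg)+(2\nabla^2\varphi+\mathcal L_Yg-2\partial_tg).
$$
The first bracket is at least $kg$. The second is of divergence type. After one integration by parts its contribution is bounded by
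$$
 C\int|T||\nabla h|\big(|\nabla^2h|+|\nabla h|^2+T_+|\nabla h|\big)d\nu\le C\sqrt{\cB\,(\cA+\cB+I)} .
$$
By (\ref{weight}) the term with $\Box_\mu v$ is at least $\frac c\eps\cB-C\eps I$. Young's inequality finishes the proof.
\qed

On $\M$ we define, for $\s>0$,
$$
 \cW(\nu,\s)=\s I_v+H-\tfrac N2\log(4\pi\s)-N,\qquad W(t,\s)=\inf_\nu\cW(\nu,\s),
$$
using the geometry at time $t$. The function $W$ is continuous, and the infimum is attained by a smooth positive measure \cite{rot}. Put $\cC=\int|\nabla^2h-\frac g{2\s}|^2d\nu$.

\begin{Corollary}\label{mono}
If $d\s/dt=-1$ and $\s\le\bar t+2$, then along the backward flow $\nu$
$$
 \frac d{dt}\cW\ge\s\Big(\cC+\frac c\eps\cB\Big)-\frac{\sqrt\eps}\s .
$$
\end{Corollary}
\proof
We have $\frac d{dt}\cW\ge\s\frac d{dt}I_v-2I+\frac N{2\s}$. Since $|I-\int\Delta h\,d\nu|\le C\sqrt\cB$, we get $2\s\cA-2I+\frac N{2\s}\ge2\s\cC-C\sqrt\cB$. Now use Lemma \ref{fisher}, (\ref{L4}) and $\cA\le2\cC+C\s^{-2}$. The error which remains is at most $C\eps(\s+\s^{-1})$.
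\qed

\begin{Proposition}\label{noncoll}
Suppose that the flow starts at time $0$. There is a constant $\kappa$, depending on $\alpha(0)$, such that
\begin{equation}\label{kappa}
 W(t,\s)\ge-\kappa+\sqrt\eps\,\log\s\qquad\mbox{for }\s\le1 .
\end{equation}
For a suitable choice of $\bar t=\bar t(n)$ this holds at times $t\ge\bar t$ with $\kappa=\kappa(n)$.
\end{Proposition}
\proof
For the first statement apply Corollary \ref{mono} down to time $0$, where $W(0,\s)$ is bounded below for $\s\le\bar t+2$. For the second apply it down to time $t-\bar t$. It then suffices to show that $H\ge-C$ at that time for every backward flow starting at time $t$. Since $H$ is concave, we may start from a point mass. Since $\M$ is a product, we may work on $S$. Let $\bar\nu_x$ and $\nu_x=u_x\mu$ be the two backward flows of the point $x\in S$, taken at time $t-\bar t$.

Lemma \ref{fisher} and (\ref{L4}) give $\frac d{dt}I_v\ge cI_v^2+\frac12I_v$. Therefore
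\begin{equation}\label{Ismall}
 I(\nu_x)\le Ce^{-\bar t/2}.
\end{equation}
Next we need a Poincar\'e inequality whose constant is independent of $\bar t$; we argue as in \cite{led}. Let $0\le f\le1$ be given at time $t-\bar t$, extend it by $\Box f=0$, and let $s$ be the elapsed time. Lemma \ref{super} gives $\Box|\nabla f|\le-\frac12|\nabla f|$ weakly, and $\Box(2s|\nabla f|^2+f^2)\le0$. In particular $|\nabla f|\le(2s)^{-1/2}$. Hence
$$
 \mathrm{Var}_{\bar\nu_x}f=2\int_0^{\bar t}\!\!\int|\nabla f|^2d\bar\nu\,ds\le 2\int_0^\infty\frac{e^{-s/2}}{\sqrt{2s}}\,ds\,\int|\nabla f|\,d\bar\nu_x .
$$
Applied to approximations of characteristic functions, this bounds the Cheeger constant of $\bar\nu_x$ from below. By the coarea formula $\bar\nu_x$ satisfies the $L^{4/3}$--Poincar\'e inequality. Using Lemma \ref{compare} twice we find, for every smooth $f$,
\begin{equation}\label{poinc}
 \inf_{b\in\R}\|f-b\|_{L^1(\nu_x)}\le C\|\nabla f\|_{L^2(\nu_x)} .
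\end{equation}

For $x,y\in S$ let $f=(u_y-u_x)/(u_x+u_y)$. Then $\int|\nabla f|^2d(\nu_x+\nu_y)\le C(I(\nu_x)+I(\nu_y))$. Put $\eta=1/100$. By (\ref{Ismall}) and (\ref{poinc}) we can fix $\bar t$ so large that there are always numbers $b_x$, $b_y$, $b$ with
$$
 \int|f-b_x|\,d\nu_x+\int|f-b_y|\,d\nu_y\le\eta,\qquad \int|\log u_x+b|\,d\nu_x\le\eta .
$$
Suppose that $D(x,y)=\int|u_x-u_y|\,d\mu\le1$. Then $\int\min(u_x,u_y)\,d\mu\ge\frac12$, so $|b_x-b_y|\le2\eta$ and $\int|f-b_x|\,d(\nu_x+\nu_y)\le3\eta$. As $\int f\,d(\nu_x+\nu_y)=0$, it follows that $D(x,y)=\int|f|\,d(\nu_x+\nu_y)\le6\eta$. The function $D$ is continuous and $S$ is connected, so $D\le6\eta$ for all pairs.

Since $\mu$ is preserved by the backward flow, the $\mu$--average of $u_y$ over $y$ is the constant $1/\mu(S)$. Thus $\int|u_x-1/\mu(S)|\,d\mu\le6\eta$, and $u_x\le2/\mu(S)$ on a set of $\nu_x$--measure at least $\frac12$. This gives $b\ge\log(\mu(S)/2)-2\eta$ and $H(\nu_x)\ge\log\mu(S)-1$. We conclude by (\ref{mass}).
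\qed

\section{Potentials and Almost Homotheties}

In this section we work on $\M$ and identify 1--forms with vector fields.

\subsection{Pointwise Estimates}

A {\it potential} is a triple of 1--forms $a=\alpha+d_\vartheta f$ with $f:\M\to\R^3$. It satisfies $d_\vartheta a=\hat\om$, so
\begin{equation}\label{da}
 da_i=J_i+O(\eps+|a|).
\end{equation}
There is a unique decomposition
$$
 a_i=b_i+J_iU,\qquad \sum J_ib_i=0,
$$
and it is orthogonal. For $0\le\lambda\le1$ we put $|a|_\lambda^2=|b|^2+\lambda|JU|^2$ and $z=b+\lambda JU$. We also write $|\nabla a|_\lambda^2=\sum_l|\nabla_{e_l}a|_\lambda^2$. By (\ref{Jest}),
\begin{equation}\label{gradz}
 |\nabla z|\le|\nabla a|_\lambda+CT_+|a| .
\end{equation}
The next lemma is a pointwise Korn inequality. It uses all three forms in an essential way.

\begin{Lemma}\label{korn}
There is $C_0=C_0(n)\ge2$ such that $|\nabla z|\le C_0\big(|\sym\nabla z|+\lambda+\eps+T_+|a|\big)$.
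\end{Lemma}
\proof
Consider the endomorphisms $Z_i=\nabla z_i-\frac\lambda2J_i$ and $\Xi=\nabla U-\frac12\mathrm{id}$. Let $\rho$ be the map (\ref{rho}) on $T\M$, and let $\Xi_0$ be the part of $\Xi$ orthogonal to $\ker\rho$. We have $z=a-(1-\lambda)JU$ and $\sum J_iz_i=-3\lambda U$. Differentiating and using (\ref{da}), we get, up to errors $O(\eps+T_+|a|)$,
$$
 Z_i-Z_i^t=-(1-\lambda)\rho(\Xi_0)_i,\qquad \sum J_iZ_i=-3\lambda\Xi .
$$
Up to such errors multiplied by $|\Xi_0|$, it follows that
$$
 0\le3\lambda|\Xi_0|^2=\sum\la Z_i,J_i\Xi_0\ra=\sum\la\sym\nabla z_i,J_i\Xi_0\ra-\tfrac{1-\lambda}4|\rho(\Xi_0)|^2 .
$$
Since $|\Xi_0|\le C|\rho(\Xi_0)|$, this bounds $(1-\lambda)|\rho(\Xi_0)|$, and hence the skew part of $Z$, by $C(|\sym\nabla z|+\eps+T_+|a|)$.
\qed

\begin{Lemma}\label{homothety}
Every potential determines a vector field $X$ with $|X|\le C|a|$ such that
$$
 \Div_\mu X=\tfrac N2+O(|a|),\qquad \mathcal L_Xg=g+\Div\Theta+O(\eps+T_+|a|),\qquad |\Theta|\le C(|b|+\eps|a|) .
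$$
\end{Lemma}
\proof
Let $\hat\Omega=\sum\hat\om_i^2$. Because $\beta_i\wedge\beta_j=2\delta_{ij}\,\vartheta\wedge\alpha_1\wedge\alpha_2\wedge\alpha_3$, the form $\hat\Omega^{n+1}$ is a constant multiple of $\mu$. Define $X$ by
$$
 \iota_X\hat\Omega^{n+1}=2(n+1)\sum a_i\wedge\hat\om_i\wedge\hat\Omega^n .
$$
Applying $d$ gives $\Div_\mu X=\frac N2(1-\vartheta(X))$.

Suppose for a moment that $\hat\om_i=J_i$ at a point. There the map $a\mapsto X$ is $\Sp(1)\cdot\Sp(n+1)$--equivariant and sends $JU$ to $U$. It vanishes on the triples $b$, since these form an irreducible representation of dimension $2N$. In general, therefore, $\hat b=a-JX$ satisfies $|\hat b|\le|b|+C\eps|a|$. By (\ref{da}),
$$
 \rho(\nabla X)=\rho(\tfrac12\mathrm{id})-d\hat b+O(\eps+T_+|a|).
$$
The kernel of $\rho$ consists of skew endomorphisms, so there is an equivariant linear map $\Gamma$ on triples with $\Gamma\rho(\Xi)=\Xi+\Xi^t$. We apply $\Gamma$ to the last equation and use $|\nabla\Gamma|\le CT_+$.
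\qed

A potential given at one time can be continued forward by solving the linear parabolic equation $\partial_tf=-d_\vartheta^*a$. We call the resulting family {\it caloric}.

\begin{Lemma}\label{caloric}
Let $\lambda_0,\eta>0$, let $\lambda=\lambda(t)\in[\lambda_0,1]$, and let $\eps$ be small in terms of $\lambda_0$ and $\eta$. If $a$ is caloric, then $e=w|a|^2_\lambda$ satisfies
$$
 \Box e\le w\,\frac{d\lambda}{dt}\,|JU|^2-(2-\eta)|\nabla a|_\lambda^2-\frac c\eps|T|^2e+C'e+\eta,\qquad C'=C'(n,\lambda_0,\eta).
$$
\end{Lemma}
\proof
Since $\vartheta$ is parallel, $d_\vartheta d_\vartheta^*+d_\vartheta^*d_\vartheta=-\Delta+\Ric+1$ on 1--forms. Hence
$$
 (D_t-\Delta)a=-\tfrac12(\partial_tg+2\Ric)a-a+\tau+d_\vartheta^*\hat\om=O(T_+^2|a|+T_+)
$$
by (\ref{superM}). With (\ref{Jest}) this gives
$$
 \Box|a|_\lambda^2\le\frac{d\lambda}{dt}|JU|^2-2|\nabla a|^2_\lambda+CT_+|a|\big(|\nabla a|+T_+|a|+1\big).
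$$
The cross term $\la\nabla w,\nabla|a|_\lambda^2\ra$ is bounded by the last summand too. By Young's inequality that summand is at most $\eta|\nabla a|_\lambda^2+C'T_+^2e+\eta$. The term $C'|T|^2e$ is absorbed by (\ref{weight}).
\qed

\subsection{Almost Conical Scales}

\begin{Proposition}\label{key}
There are $m\ge2$ and $\delta_0>0$, depending only on $n$, such that for every $0<\delta\le\delta_0$ there is $\s_\delta>0$ with the following property for all sufficiently small $\eps$. Let $\s_1\le\s_\delta$ and $\s^*\le\s_1^m$. Suppose that the flow is defined on $[t^*-\s_1,t^*]$ and that
\begin{equation}\label{slow}
 W(t^*+\s^*-\s,\s)\ge W(t^*,\s^*)-2\delta\log(\s/\s^*)\qquad\mbox{for }\s^*\le\s\le\s_1 .
\end{equation}
Then every minimizer $\nu^*$ for $W(t^*,\s^*)$ satisfies $\s^*I_v>\frac N2-\delta$.
\end{Proposition}
\proof
Put $\gamma=1/(4C_0^2)$ and $m=1+4/\gamma$. The other constants are chosen in the following order. Step 2 fixes a number $\beta_0=\beta_0(n)$, and Step 3 fixes $\delta_0$. Given $\delta$, Step 4 fixes a large number $L$. We put $\lambda_0=\exp(-2L)$ and $\eta=\min(\gamma,\lambda_0)$. Finally $\eps$ and $\s_\delta$ are small in terms of all of these. The constants $c$, $C$ depend only on $n$.

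\step{Step 1: The backward flows.}
Let $\nu$ and $\bar\nu$ be the backward flows of $\nu^*$, parametrized by $\s=t^*+\s^*-t$. By (\ref{slow}) and Corollary \ref{mono},
\begin{equation}\label{conical}
 \int_{\s^*}^\s s\Big(\cC+\frac c\eps\cB\Big)ds\le3\delta\log(\s/\s^*) .
\end{equation}
Put
$$
 \beta(\s)=\s^2(\cC+\cB)+\s\int\big(|T|^2+|\nabla(h-\bar h)|^2\big)d\bar\nu ,
$$
and call $\s$ {\it good} if $\beta(\s)\le\beta_0$. By (\ref{conical}) and Lemma \ref{compare},
\begin{equation}\label{beta}
 \int_{\s^*}^\s\beta\,\frac{ds}s\le4\delta\log(\s/\s^*)\qquad\mbox{for }5\s^*\le\s\le\s_1 .
\end{equation}

Writing $\mathrm{Ent}\,f=\int f\log f-\int f\,\log\int f$, we claim that
\begin{equation}\label{lsi}
 \mathrm{Ent}_{\bar\nu}f^2\le4\s\int|\nabla f|^2d\bar\nu .
\end{equation}
If $\int f^2d\nu^*=1$, the Euler--Lagrange equation of $\nu^*$ gives
$$
 \cW(f^2\nu^*,\s^*)-\cW(\nu^*,\s^*)=4\s^*\int v|\nabla f|^2d\nu^*-\mathrm{Ent}_{\nu^*}f^2 .
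$$
This proves (\ref{lsi}) at $\s^*$. For larger $\s$ we argue as in \cite{hn}. Extend a positive function $u$ forward by $\Box u=0$. Then $\frac d{dt}\mathrm{Ent}_{\bar\nu}u=-\int u^{-1}|\nabla u|^2d\bar\nu$, and the last integral is nonincreasing in $t$ by (\ref{superM}). Integrating up to $t^*$ gives (\ref{lsi}) for $f^2=u$.

\step{Step 2: The best potential.}
Put $\ell=\log(\s/5\s^*)$. Let $\lambda=\lambda_0$ for $\ell\le0$ and $\lambda=\min\{1,\exp(2\ell-2L)\}$ for $\ell\ge0$. Define
$$
 \Phi(\s)=\min_a\int w|a|_\lambda^2\,d\bar\nu ,
$$
where the minimum runs over all potentials at the corresponding time. This is a linear elliptic variational problem for $f$. It has a smooth minimizer, which satisfies $\Div_{\bar\nu}(wz_i)=w\,\vartheta(z_i)$. Hence
\begin{equation}\label{coulomb}
 |\Div_{\bar\nu}z_i|\le CT_+|a| .
\end{equation}
The choice $a=\alpha$ shows that $\Phi\le6$. The function $\Phi$ is locally Lipschitz. We use the caloric continuation of the minimizer as a competitor at later times. Lemma \ref{caloric} then gives, for almost all $\s$,
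\begin{equation}\label{Phidot}
 \frac{d\Phi}{d\s}\ge\cD+\frac{d\lambda}{d\s}\int w|JU|^2d\bar\nu-C'\Phi-\eta,\qquad
 \cD=\int\Big((2-\eta)|\nabla a|_\lambda^2+\frac c\eps|T|^2e\Big)d\bar\nu .
\end{equation}
We claim that, for a suitable $\beta_0$, every good $\s$ satisfies
\begin{equation}\label{gap}
 \s\cD\ge(1+3\gamma)\int|z|^2d\bar\nu-\gamma\Phi-\frac2{\beta_0}\lambda\s .
\end{equation}

Since $\int|z|^2d\bar\nu\le\Phi$, we may assume that $\s\cD\le2\Phi$ and $\lambda\s\le\beta_0\Phi$. Then
$$
 \s\int T_+^2|a|^2d\bar\nu\le C(\eps+\s)\lambda_0^{-1}\Phi\le\beta_0\Phi .
$$
For the proof of (\ref{gap}) we divide $z$ by $\sqrt\Phi$ and measure lengths in units of $\sqrt\s$. Let $\|\cdot\|$ be the norm of $L^2(\bar\nu)$. Then $\|z\|\le1$, and (\ref{gradz}) gives
\begin{equation}\label{zbound}
 (2-\eta)\|\nabla z\|^2\le\s\cD/\Phi+C\sqrt{\beta_0}\le C .
\end{equation}
For large $R$ choose a cutoff function $\chi$ which is $1$ on $[0,R]$ and $0$ on $[R^2,\infty)$, with $|s\chi'(s)|\le2/\log R$. Put $\zeta=\chi(|z|)z$. Then $|\zeta|\le R^2$ and $|\nabla\zeta-\chi\nabla z|\le2|\nabla z|/\log R$. Lemma \ref{korn} and (\ref{coulomb}) yield
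$$
 \|\nabla\zeta\|\le C_0\|\sym\nabla\zeta\|+Co,\qquad \|\Div_{\bar\nu}\zeta_i\|\le Co,\qquad o:=\sqrt{\beta_0}+1/\log R .
$$
Applying (\ref{lsi}) to $|z|$ yields $\|\zeta\|^2\ge\|z\|^2-C/\log R$. We now use the integrated Bochner formula
\begin{equation}\label{yano}
 \|\nabla\zeta\|^2-2\|\sym\nabla\zeta\|^2+\sum_i\|\Div_{\bar\nu}\zeta_i\|^2=\sum_i\int\big(\Ric+\nabla^2(\bar h+\varphi)\big)(\zeta_i,\zeta_i)\,d\bar\nu .
\end{equation}
By (\ref{superM}) the tensor on the right is at least
$$
 \tfrac12g+\big(\nabla^2h-\tfrac12g\big)+\big(\nabla^2(\bar h-h)+\nabla^2\varphi-\tfrac12\partial_tg\big).
$$
As $\s$ is good, Lemma \ref{compare} shows that the first bracket has $L^1(\bar\nu)$--norm at most $2\sqrt{\beta_0}$. Together with (\ref{L4}) it also gives $\|\nabla h\|\le C$, and hence $\|\nabla(\bar h+\varphi)\|\le C$. The second bracket equals $\Div\Theta+\Theta'$ with $\|\Theta\|\le C\sqrt{\beta_0}$ and $\int|\Theta'||\zeta|^2d\bar\nu\le C\beta_0$. After an integration by parts, both brackets contribute at most $CR^4\sqrt{\beta_0}$ in absolute value. Since $C_0^{-2}=4\gamma$, equation (\ref{yano}) gives
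$$
 (1-4\gamma)\|\nabla z\|^2\ge\tfrac12\|z\|^2-C/\log R-CR^4\sqrt{\beta_0} .
$$
We choose first $R$ large and then $\beta_0$ small, both depending only on $n$. As $(1-\frac\gamma2)/(1-4\gamma)\ge1+3\gamma$, the last inequality and (\ref{zbound}) prove (\ref{gap}).

\step{Step 3: Decay.}
Put $\Psi=\Phi/\s$ and consider $\ell\ge0$. Either $\lambda=1$ and $z=a$, or $\s\,d\lambda/d\s=2\lambda$. In both cases
$$
 (1+3\gamma)|z|^2+\s\frac{d\lambda}{d\s}|JU|^2\ge(1+3\gamma)|a|_\lambda^2 .
$$
So (\ref{Phidot}) and (\ref{gap}) give, almost everywhere,
$$
 \frac{d\Psi}{d\ell}\ge\gamma\Psi-C\lambda\quad\mbox{if $\s$ is good},\qquad\quad
 \frac{d\Psi}{d\ell}\ge-2\Psi-C\lambda\quad\mbox{always}.
$$
By (\ref{beta}) the values in $[0,\ell]$ which are not good have measure at most $4\delta(\ell+2)/\beta_0$. For small $\delta_0$ the integrating factor of this differential inequality is therefore at most $2\exp(-\gamma\ell/2)$. Integrating from $5\s^*$ to $\s_1$ gives
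$$
 \Psi(5\s^*)\le C\Big(\frac{\s^*}{\s_1}\Big)^{\gamma/2}\frac1{\s_1}+C\int_0^\infty\exp(-\gamma\ell/2)\,\lambda\,d\ell\le C\s_1+C\exp(-\gamma L/2).
$$

Let $a$ be the caloric continuation of the minimizer at $5\s^*$, and put $u=(e+\eta\s)^{3/4}$. We have $|\nabla e|^2\le5e|\nabla a|_\lambda^2+C'T_+^2e^2$, so Lemma \ref{caloric} gives $\Box u\le C'u$. By (\ref{lsi}) and Gross's computation \cite{gross}, the quantity $\exp(-C't)\|u\|_{L^p(\bar\nu)}$ is nonincreasing in $t$ if $(p-1)\s$ is constant. We take $p=4/3$ at $5\s^*$ and $p=8/3$ at $\s^*$. This gives $\|e\|_{L^2(\nu^*)}\le10\s^*(\Psi(5\s^*)+\eta)$. Thus, at time $t^*$,
\begin{equation}\label{final}
 \|b\|_{L^4(\nu^*)}\le C\exp(-\gamma L/4)\sqrt{\s^*},\qquad \|a\|_{L^4(\nu^*)}\le C\exp(L)\sqrt{\s^*} .
\end{equation}

\step{Step 4: The first variation.}
We now work at time $t^*$ and omit the asterisks. Dividing (\ref{conical}) by the logarithm and passing to the lower endpoint gives $\s^2(\cC+\frac c\eps\cB)\le3\delta$. With (\ref{L4}) this yields
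\begin{equation}\label{inst}
 \cA+\int|\nabla h|^4d\nu\le C\s^{-2},\qquad \cB\le C\eps\s^{-2}.
\end{equation}
Let $X$ be the vector field of Lemma \ref{homothety}. The derivative of $\cW$ vanishes when $\nu$ is pulled back by the flow of $X$. This means
$$
 \s\int\Big(v(\mathcal L_Xg)(\nabla h,\nabla h)-(Xv)|\nabla h|^2+2\Div_\mu X\,\Div_\nu(v\nabla h)\Big)d\nu=\int\Div_\mu X\,d\nu .
$$
We insert Lemma \ref{homothety}, integrate the term $\Div\Theta$ by parts, and use $\int\Div_\nu(v\nabla h)\,d\nu=0$. This bounds $|\s I_v-\frac N2|$ by a constant times
$$
 \eps+\s\int\Big(|\Theta||\nabla h|\big(|\nabla^2h|+|\nabla h|^2\big)+T_+|a||\nabla h|^2+|a||\Div_\nu(v\nabla h)|\Big)d\nu+\int|a|\,d\nu .
$$
H\"older's inequality, (\ref{final}) and (\ref{inst}) give
$$
 \big|\s I_v-\tfrac N2\big|\le C\exp(-\gamma L/4)+C\exp(L)\big(\sqrt\eps+\sqrt\s\big).
$$
We choose $L$ so that the first summand is less than $\delta/2$. The second is less than $\delta/2$ for small $\eps$ and $\s_\delta$.
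\qed

\section{Proof of the Theorem}

We measure the regularity of the flow by
$$
 \Lambda(t)=1+\sup_M\big(|R|+|\nabla T|+|T|^2\big)+\mathrm{inj}(\M)^{-2}.
$$
The following lemma is proved in Appendix \ref{appB}.

\begin{Lemma}\label{scale}
There are $0<c_1\le c_0<1$, depending only on $n$, such that the following holds for small $\eps$.
\begin{enumerate}
\item[(a)] If $\Lambda(t)\le r^{-2}$, then $W(t,\s)\ge-c_0$ for $\s\le c_1r^2$.
\item[(b)] Let $r\le c_0$. If $\Lambda\le2r^{-2}$ on $[t-r^2,t]$ and $\Lambda(t)\ge\frac12r^{-2}$, then $W(t,\s)\le-3c_0$ for some $\s\le r^2/c_0$.
\end{enumerate}
\end{Lemma}

\begin{Proposition}\label{regular}
Let $\eps$ be small in terms of $n$ alone. If the flow is smooth and satisfies (\ref{kappa}) on an interval $[t_1,t_2]$ of length at most $1$, then $(t-t_1)^{2m}\Lambda(t)\le K(n,\kappa)$ on this interval.
\end{Proposition}
\proof
Fix $\delta\le\delta_0$ with $\delta\log(1/c_0c_1)\le c_0$, and let $\sqrt\eps\le\delta/2$. Shift time so that $t_1=0$, and suppose that $K=\sup t^{2m}\Lambda(t)$ is very large. Put $\theta=c_1/K$ and consider
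$$
 F(t,\s)=W(t,\s)+\delta\log\frac\s{\theta t^{2m}}\qquad\mbox{for}\quad0<t\le t_2,\quad\theta t^{2m}\le\s\le t .
$$
By Lemma \ref{scale}(a) we have $F\ge-c_0$ where $\s=\theta t^{2m}$. The same holds for all $\s$ when $t$ is close to $0$, because $\Lambda$ is bounded on $[0,t_2]$. Choose $t_0$ with $t_0^{2m}\Lambda(t_0)\ge K/2$ and apply Lemma \ref{scale}(b) with $r^2=t_0^{2m}/K$. By part (a) the resulting point lies in the domain of $F$, and there $F\le-2c_0$. Hence $F$ attains a negative minimum at a point $(t^*,\s^*)$ with $\s^*>\theta(t^*)^{2m}$.

Let $\nu^*$ be a minimizer for $W(t^*,\s^*)$. Since $\s$ can be decreased from $\s^*$, the derivative of $\cW(\nu^*,\s)+\delta\log\s$ at $\s^*$ is nonpositive. This says
\begin{equation}\label{deficit}
 \s^*I_v\le\tfrac N2-\delta .
\end{equation}
From $F(t^*,\s^*)<0$ and (\ref{kappa}) we get $(\s^*)^{3/2}\le\exp(\kappa/\delta)\,\theta\,(t^*)^{2m}$. Put $\s_1=t^*\min\{\s_\delta,\frac1{2m+1}\}$. If $K$ is large in terms of $n$ and $\kappa$, then $\s^*\le\s_1^m$. For $\s^*\le\s\le\s_1$ and $t=t^*+\s^*-\s$, the point $(t,\s)$ lies in the domain of $F$ and $t\ge2m\s$. The last inequality gives $2m\log(t^*/t)\le\log(\s/\s^*)$. So the minimality of $F$ implies (\ref{slow}), and Proposition \ref{key} contradicts (\ref{deficit}).
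\qed

\noindent{\bf Proof of Theorem \ref{main}.}\hskip2mm
Suppose that the theorem fails for a sequence of $\eps_l$--pinched connections $\alpha_l$ on bundles $S_l\to M_l$, with $\eps_l\to0$. Start the flow (\ref{flow}) at $\alpha_l$. By (\ref{maxpr}) and the maximum principle, $|q|\le C\eps_l$ as long as the flow exists and $t\le\bar t+1$. So all the results above apply for large $l$.

By Proposition \ref{regular} and the first statement of Proposition \ref{noncoll}, $\Lambda$ cannot become unbounded during this time. By Lemma \ref{shi} the flow therefore exists on $[0,\bar t+1]$. The second statement of Proposition \ref{noncoll} now bounds $\Lambda$ on $[\bar t+\frac12,\bar t+1]$ independently of $l$.

At time $\bar t+1$ all derivatives of $R$ and $\om$ are thus uniformly bounded. Unit balls in $\M_l$ have volume bounded below. The same holds in $M_l$, because $\M_l\to M_l$ is a Riemannian submersion whose fibres have a fixed volume. By Cheeger--Gromov compactness, with radial gauges for the connections, a subsequence converges smoothly in the pointed sense to a complete manifold $(M_\infty,g_\infty)$ with a bundle $S_\infty$ and a connection $\alpha_\infty$.

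In the limit $q=0$, so $T=0$ by (\ref{chain}) and Lemma \ref{convex}. Hence $J$ is parallel, $g_\infty$ is quaternionic K\"ahler, and $(S_\infty,\alpha_\infty)$ is its canonical bundle. Moreover $\tau=0$, and (\ref{dtau}) gives $\Ric=(n+2)g_\infty$. By Myers' theorem $M_\infty$ is compact. For large $l$ there are therefore bundle isomorphisms $S_\infty\to S_l$, covering diffeomorphisms, under which $\alpha_l(\bar t+1)$ converges smoothly to $\alpha_\infty$. The flow, followed by a straight segment, is a path of fat connections from $\alpha_l$ to the canonical connection. This contradicts the choice of the sequence.
\qed

\noindent{\bf Proof of Corollary \ref{cor}.}\hskip2mm
By \cite{oai1} and \cite[Theorem 1.1]{hlw}, every compact connected positive quaternionic K\"ahler manifold of dimension at least $8$ is homothetic to a Wolf space. For a fat connection, $d\alpha_1=\om_1+\alpha_2\wedge\alpha_3$ descends to a symplectic form on $S/\SO(2)$ whose cohomology class does not depend on $\alpha$. Moser's theorem gives (i). In case (ii) the quaternionic K\"ahler manifold is $\HP^n$ by Salamon's theorem \cite{sal}, and the lift is unique because $\HP^n$ is simply connected.
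\qed

\appendix
\section{Short Time Existence and Derivative Estimates}\label{appA}

\begin{Lemma}\label{shi}
The flow (\ref{flow}) has a solution for a short time for every smooth initial connection with $|q|$ small. If $|q|\le\eps$ and $\Lambda\le2r^{-2}$ on $[t-r^2,t]$, then $|\nabla^kR|+|\nabla^{k+1}T|\le C_kr^{-k-2}$ at time $t$. The solution extends as long as $|q|\le\eps$ and $\Lambda$ stays bounded.
\end{Lemma}
\proof
We use DeTurck's method. Let $\Gamma^0$ and $d_0^*$ be the Christoffel symbols and the codifferential of the initial data, and put $V=g^{kl}(\Gamma_{kl}-\Gamma^0_{kl})$. In coordinates, and up to terms of lower order,
$$
 \Delta\om=g^{kl}\partial_k\partial_l\om-(g^{kl}\partial_k\Gamma_l)\cdot\om,\qquad
 \Ric=\partial V-g^{kl}\partial_k\Gamma_l,\qquad
 d_\alpha\iota_V\om=\partial V\cdot\om .
$$
By (\ref{dtau}) the principal part of $d_\alpha(\tau+\iota_V\om)$ is therefore $g^{kl}\partial_k\partial_l\om$. So the principal symbol $s(p)$ of the second order operator $\alpha\mapsto\tau+\iota_V\om$ satisfies $p\wedge s(p)a=-|p|^2p\wedge a$. It vanishes on $p\otimes\R^3$, since second derivatives of $\alpha$ enter only through $\partial\om$. Consequently the equation
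$$
 \partial_t\alpha=\tau+\iota_V\om-d_\alpha d_0^*(\alpha-\alpha(0))
$$
has a triangular symbol with negative eigenvalues. It is a quasilinear system which is parabolic in the sense of Petrowski, and it has a smooth solution for a short time \cite[Ch.~15]{tay}. The two added terms are the Lie derivative of $\alpha$ along an invariant vector field on $S$. Pulling back by the flow of the opposite vector field gives a solution of (\ref{flow}).

In the rest of the proof $*$ may have coefficients which are smooth equivariant functions of $\om$. When (\ref{dtau}) is differentiated, terms with $\nabla\Ric$ arise from $\Ric\cdot\om$, from the time derivative of $\nabla$, and from $[\nabla,\Delta]$. They cancel by the contracted Bianchi identity, as they do for the Ricci flow. With $E_1=\partial_tg+2\Ric=T*T+G'(Z)$ we obtain
$$
 (\partial_t-\Delta)T=R*T+T*\nabla T+T*T*T+\om*T,\qquad (\partial_t-\Delta)R=R*R+R*E_1+\nabla^2E_1 .
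$$
Rescale to $r=1$ and put $\mathcal U=(R,\nabla T)$. For $k\ge1$ the expression $(\partial_t-\Delta)\nabla^k\mathcal U$ is the sum of $T*\nabla^{k+1}\mathcal U$ and terms of lower order which are at most linear in $\nabla^k\mathcal U$. If the lower derivatives are bounded, it follows that
$$
 (\partial_t-\Delta)|\nabla^k\mathcal U|^2\le-|\nabla^{k+1}\mathcal U|^2+C_k(1+|\nabla^k\mathcal U|^2),
$$
and this also holds for $k=0$. The estimates follow by induction from the maximum principle for $(t-t_k)|\nabla^k\mathcal U|^2+C_k'|\nabla^{k-1}\mathcal U|^2$, with increasing starting times $t_k$ and large $C_k'$. If $\Lambda$ stays bounded, they bound all derivatives of $\partial_tg$ and $\partial_t\alpha$. The solution then has a smooth limit at the end of the interval and can be continued.
\qed

\section{The Entropy at the Curvature Scale}\label{appB}

We prove Lemma \ref{scale}, beginning with part (b), which determines $c_0$.

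If no $c_0$ works, there is a sequence of counterexamples with $c_0$, $r$ and $\eps$ tending to zero. Choose base points in $\M$ at which $|R|+|\nabla T|+|T|^2$ or $\mathrm{inj}^{-2}$ is at least $\frac15r^{-2}$, and rescale to $r=1$. By Lemma \ref{shi} a subsequence of the manifolds $\M$ at time $t$ converges smoothly to a complete manifold.

The function $\psi$ tends to zero and has bounded derivatives of all orders, so $\Delta\psi\to0$. By (\ref{chain}) and Lemma \ref{convex} we get $T\to0$, and by interpolation $\nabla T\to0$. Hence $\partial_tg\to0$, and the limit is Ricci flat by (\ref{superM}). The weights $v$ and $\exp(-\varphi)$ tend to $1$. So the limit satisfies $\cW(\nu,\s)\ge0$ for all $\s>0$ and all compactly supported $\nu$, which is the logarithmic Sobolev inequality with the Euclidean constant. A complete manifold with $\Ric\ge0$ satisfying this inequality is isometric to $\R^N$ (\cite{bcl}, \cite{ni}). Thus the curvature of $\M$ tends to zero at the base points, and the injectivity radius there tends to infinity. By O'Neill's formula the rescaled curvature of $M$ tends to zero too. This contradicts the choice of the base points.

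For part (a) write $\nu=\phi^2\mu$, so that $I_v=4\int v|\nabla\phi|^2d\mu$. Given $\eta>0$, the bound on $\Lambda$ provides a partition of unity $\sum\chi_j^2=1$ with $\sum|\nabla\chi_j|^2\le C_\eta r^{-2}$, subordinate to charts which are $(1+\eta)$--bi--Lipschitz to Euclidean balls. Put $\phi_j=\chi_j\phi$ and $m_j=\int\phi_j^2d\mu$. The Euclidean logarithmic Sobolev inequality gives
$$
 \int\big(4\s v|\nabla\phi_j|^2-\phi_j^2\log\phi_j^2\big)d\mu\ge m_j\big(\tfrac N2\log(4\pi\s)+N-C(\eta+\eps)\big)-m_j\log m_j .
$$
We sum over $j$ and use Jensen's inequality $m_j\log m_j\le\int\chi_j^2\log\chi_j^2\,d\nu$. The result is
$$
 \cW(\nu,\s)\ge-C(\eta+\eps)-4C_\eta\s r^{-2}.
$$
Choosing first $\eta$ and then $c_1$ small proves (a).
\qed

\begin{thebibliography}{99}\small
\bibitem{bcl} D.~Bakry, D.~Concordet, M.~Ledoux, {\it Optimal heat kernel bounds under logarithmic Sobolev inequalities}, ESAIM Probab. Statist. {\bf1} (1997).
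\bibitem{besse} A.~Besse, {\it Einstein Manifolds}, Springer, 1987.
\bibitem{cmt} G.~Carron, I.~Mondello, D.~Tewodrose, {\it Kato meets Bakry--\'Emery}, arXiv:2305.07428.
\bibitem{don} S.~Donaldson, {\it Two--forms on four--manifolds and elliptic equations}, in: Inspired by S.~S.~Chern, World Scientific, 2006.
\bibitem{dwi} S.~Dwivedi, {\it Ricci--harmonic flow of $G_2$ and Spin(7)--structures}, arXiv:2601.05210.
\bibitem{fflms} D.~Fadel, U.~Fowdar, E.~Loubeau, A.~Moreno, H.~S\'a Earp, {\it Flows of geometric structures II}, arXiv:2607.23231.
\bibitem{fine} J.~Fine, {\it A gauge theoretic approach to the anti--self--dual Einstein equations}, arXiv:1111.5005.
\bibitem{fp} J.~Fine, D.~Panov, {\it Symplectic Calabi--Yau manifolds, minimal surfaces and the hyperbolic geometry of the conifold}, J. Differential Geom. {\bf82} (2009).
\bibitem{fy} J.~Fine, C.~Yao, {\it Hypersymplectic 4--manifolds, the $G_2$--Laplacian flow, and extension assuming bounded scalar curvature}, Duke Math. J. {\bf167} (2018).
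\bibitem{gross} L.~Gross, {\it Logarithmic Sobolev inequalities}, Amer. J. Math. {\bf97} (1975).
\bibitem{hn} H.--J.~Hein, A.~Naber, {\it New logarithmic Sobolev inequalities and an $\epsilon$--regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. {\bf67} (2014).
\bibitem{hit} N.~Hitchin, {\it The self--duality equations on a Riemann surface}, Proc. London Math. Soc. {\bf55} (1987).
\bibitem{hlw} Z.~Hu, K.~Liu, X.~Wan, {\it Transverse rational curves and the LeBrun--Salamon conjecture}, arXiv:2610.10410.
\bibitem{ksw} W.~Kramer, U.~Semmelmann, G.~Weingart, {\it The first eigenvalue of the Dirac operator on quaternionic K\"ahler manifolds}, Comm. Math. Phys. {\bf199} (1998).
\bibitem{ls} C.~LeBrun, S.~Salamon, {\it Strong rigidity of positive quaternion--K\"ahler manifolds}, Invent. Math. {\bf118} (1994).
\bibitem{led} M.~Ledoux, {\it A simple analytic proof of an inequality by P.~Buser}, Proc. Amer. Math. Soc. {\bf121} (1994).
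\bibitem{ni} L.~Ni, {\it The entropy formula for linear heat equation}, J. Geom. Anal. {\bf14} (2004).
\bibitem{oai1} OpenAI, {\it Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, September 2026.
\bibitem{oai2} OpenAI, {\it Deforming hypersymplectic four--manifolds to hyperk\"ahler triples}, preprint, September 2026.
\bibitem{per} G.~Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{rot} O.~Rothaus, {\it Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. {\bf42} (1981).
\bibitem{sal} S.~Salamon, {\it Quaternionic K\"ahler manifolds}, Invent. Math. {\bf67} (1982).
\bibitem{swann} A.~Swann, {\it HyperK\"ahler and quaternionic K\"ahler geometry}, Math. Ann. {\bf289} (1991).
\bibitem{tay} M.~Taylor, {\it Partial Differential Equations III}, Springer, 1996.
\bibitem{wei} A.~Weinstein, {\it Fat bundles and symplectic manifolds}, Adv. Math. {\bf37} (1980).
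\end{thebibliography}

\end{document}
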